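\documentclass[a4paper, 12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\pt}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\DeclareMathOperator{\spn}{span}

\title[Ground states of fourth-order NLS]{Uniqueness and nondegeneracy of ground states for the focusing fourth-order NLS with any subcritical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} We study the equation $\Delta^2Q+Q=|Q|^{p-1}Q$, whose ground states determine the scattering threshold of the focusing fourth-order Schr\"odinger equation. For every $d\ge2$ and every energy-subcritical $p>1$, we prove that the radial ground state is unique up to a phase and is nondegenerate in $L^2(\R^d)$. For $d\ge5$ the result holds without any symmetry assumption and classifies the optimizers of the second-order Gagliardo--Nirenberg inequality. The main tool is a comparison principle for the oscillating tails of two different fourth-order equations.

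\section{Introduction}

Fourth-order dispersion was brought into the Schr\"odinger model of self-focusing by Karpman \cite{K} and Karpman--Shagalov \cite{KS}; see also Fibich--Ilan--Papanicolaou \cite{FIP}. The focusing equation is
\begin{equation}\label{eq:4NLS}
 i\pt_tu-\Delta^2u+\varepsilon\Delta u=-|u|^{p-1}u,\qquad (t,x)\in\R\times\R^d .
\end{equation}
We take $\varepsilon=0$ and $1<p<1+8/(d-4)_+$. The Cauchy problem is then locally well-posed in $H^2(\R^d)$, and mass and energy are conserved \cite{P}.

For $p>1+8/d$, the global dynamics is described in terms of ground states. Scattering below the ground state was proved by Guo \cite{G} and Dinh \cite{D} for radial data in $d\ge2$, and by Komada--Masaki \cite{KM} for even data on the line. Komada \cite{Ko} weakened the symmetry assumption, and Inui--Komada--Nishimura \cite{IKN} removed it for $p\ge1+8/(d-1)$. Radial blow-up on the other side of the threshold is due to Boulenger--Lenzmann \cite{BL}. Much less is known about the ground state itself. For the second-order equation, its uniqueness \cite{Kw} and nondegeneracy \cite{W} are the starting point for the analysis of solutions near the threshold. The purpose of this paper is to establish these two properties for \eqref{eq:4NLS}.

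The function $e^{it}Q$ solves \eqref{eq:4NLS} if and only if
\begin{equation}\label{eq:Q}
 \Delta^2Q+Q=|Q|^{p-1}Q .
\end{equation}
Other positive frequencies are obtained by scaling. Put $q=p+1$ and
\[
 A(u)=\|\Delta u\|_{L^2}^2,\quad M(u)=\|u\|_{L^2}^2,\quad N(u)=\|u\|_{L^q}^q,\quad S=\tfrac12(A+M)-\tfrac1qN .
\]
A \emph{ground state} is a nonzero $H^2$ solution of \eqref{eq:Q} of least action $S$. A \emph{radial ground state} has least action among the nonzero radial solutions. Up to constant factors, these are the minimizers of $(A+M)/N^{2/q}$ on $H^2$ and on $H^2_{\rm rad}$. They exist by \cite{BN} and by the compactness of the radial Sobolev embedding, respectively. Up to dilations and constant factors, the ground states are also the optimizers of
\begin{equation}\label{eq:GN}
 N(u)\le C_{GN}\,A(u)^\alpha M(u)^\beta,\qquad \alpha=\frac{d(p-1)}8,\quad \beta=\frac q2-\alpha>0 .
\end{equation}
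The linearization at a real solution $Q$ is given by
\[
 L_\pm=\Delta^2+W_\pm,\qquad W_+=1-p|Q|^{p-1},\qquad W_-=1-|Q|^{p-1}.
\]

We prove the following theorem.

\begin{thm}[Main result]\label{thm:main}
Let $d\ge2$ and $1<p<1+8/(d-4)_+$.
\begin{enumerate}[(i)]
\item There is a real radial function $Q$ such that the radial ground states are exactly $e^{i\theta}Q$, $\theta\in\R$.
\item On $L^2(\R^d)$, the operator $L_+$ has exactly one negative eigenvalue, counted with multiplicity, $L_-\ge0$, and
\[
 \ker L_+=\spn\{\pt_1Q,\dots,\pt_dQ\},\qquad \ker L_-=\spn\{Q\}.
\]
\item If $d\ge5$, or if $p$ is an odd integer, the ground states are exactly $e^{i\theta}Q(\cdot-y)$, $\theta\in\R$, $y\in\R^d$. Hence the optimizers of \eqref{eq:GN} are exactly $cQ(\lambda(\cdot-y))$ with $c\in\mathbb C\setminus\{0\}$, $\lambda>0$, $y\in\R^d$.
\end{enumerate}
\end{thm}

\begin{cor}[Orbital stability]\label{cor:stab}
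Let $d\ge2$ and $1<p<1+8/d$. For every $\eta>0$, each solution of \eqref{eq:4NLS} with $u(0)$ sufficiently close to $Q$ in $H^2(\R^d)$ satisfies
\[
 \sup_{t\in\R}\ \inf_{\theta,y}\|u(t)-e^{i\theta}Q(\cdot-y)\|_{H^2}<\eta .
\]
\end{cor}

\begin{rem}
\begin{enumerate}
\item As pointed out in \cite{KM,Ko}, the sharpness of the scattering threshold in a symmetry class depends on the existence of a symmetric ground state. This was known for odd $p$ by Fourier rearrangement \cite{BL,LS}. By (iii), the threshold in \cite{G,D} is sharp for every intercritical $p$ when $d\ge5$.
\item If $2\le d\le4$ and $p$ is not odd, (ii) shows that $Q$ is a strict local minimizer of $(A+M)/N^{2/q}$ in $H^2$, modulo symmetries. We do not prove that it is a global minimizer in these cases.
\item Uniqueness of the optimizers of \eqref{eq:GN} was raised by Lenzmann--Sok \cite{LS}. The closest results that we know in the literature require the second-order term to dominate. Ground states are positive and radial for $\varepsilon\ge2$ \cite{BN}, and uniqueness and nondegeneracy were obtained in \cite{BCSN} by perturbation from the second-order equation. For $\varepsilon<0$, radial symmetry can fail \cite{LW}.
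\end{enumerate}
\end{rem}

The outline of the proof is that of Frank--Lenzmann \cite{FL} and Frank--Lenzmann--Silvestre \cite{FLS} for the fractional Laplacian: nondegeneracy comes first, and uniqueness follows by continuation. A radial $\psi\in\ker L_+$ is orthogonal to $(\mu-|Q|^{p-1})Q$ for every $\mu$. If $Q$ is positive and decreasing and $\psi$ changes sign once, a suitable $\mu$ makes the integrand one-signed, which is absurd. For \eqref{eq:Q}, however, both $Q$ and $\psi$ change sign infinitely often, and they solve different linear equations.

We deal with this in three steps. First, minimality forces $\{|Q|\ge1\}$ to be a ball, and this implies that $Q$ is small beyond its first zero. Second, an oscillation theorem survives on the ball $\{W_+<0\}$. Third, we regard the oscillatory integrals over $(r,\infty)$ as bilinear forms in the Cauchy data at $r$. Their entries solve differential equations in $r$, from which their signs can be read off (Lemma \ref{lem:two}). This is the main new point. Finally, we deform the dimension and the power to $(d,p)=(1,2)$, where a convexity argument gives uniqueness.

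Section \ref{sec:pre} collects facts on radial fourth-order equations. Section \ref{sec:var} derives the shape of ground states from minimality. Section \ref{sec:tail} treats the tails. Nondegeneracy is proved in Section \ref{sec:nondeg}, and the proof of Theorem \ref{thm:main} is completed in Section \ref{sec:uniq}.

\section{Preliminaries}\label{sec:pre}

Functions are real-valued unless stated otherwise. Set
\[
 F(\xi)=\tfrac12\xi^2-\tfrac1q|\xi|^q,\qquad a_*=(q/2)^{1/(p-1)}\in(1,\sqrt e),\qquad D=W_--W_+ .
\]
Thus $a_*$ is the positive zero of $F$, and \eqref{eq:Q} reads $\Delta^2Q=-F'(Q)=-W_-Q$. By standard elliptic theory, $H^2$ solutions are $C^5$ and decay exponentially with their derivatives.

For radial functions we allow any real $d\ge1$, with $\Delta=\pt_r^2+\frac{d-1}r\pt_r$. A \emph{radial solution} is a nonzero even $C^4$ solution of \eqref{eq:Q} that tends to zero at infinity. We use
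\[
 s=r^d/d,\qquad \kappa=r^{2d-2}=\text{const}\cdot s^\gamma,\qquad \gamma=2-2/d,
\]
and a dot denotes the derivative in $s$. We write $\int_a^bu\,ds=\int_a^bu\,r^{d-1}dr$, so the limits are values of $r$. Put
\[
 u_0=u,\qquad u_1=r^{d-1}u',\qquad u_2=\Delta u,\qquad u_3=r^{d-1}(\Delta u)' .
\]
Then $u_1(0)=u_3(0)=0$ for regular $u$, and
\begin{equation}\label{eq:sys}
 \dot u_0=u_1/\kappa,\qquad \dot u_1=u_2,\qquad \dot u_2=u_3/\kappa,\qquad \dot u_3=\Delta^2u .
\end{equation}
Since $u''''+u=0$ is hyperbolic, a solution of $\Delta^2u+Wu=0$ with $W\to1$ that tends to zero decays exponentially with its derivatives. We call such a solution \emph{decaying}. Every radial solution satisfies the Pohozaev identities
\begin{equation}\label{eq:Poh}
 A(Q)=\tfrac{2\alpha}qN(Q),\qquad M(Q)=\tfrac{2\beta}qN(Q),
\end{equation}
as well as
\begin{equation}\label{eq:range}
 L_+Q=-DQ,\qquad L_+(rQ')=-4W_-Q .
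\end{equation}
Its \emph{index} is the number of negative eigenvalues of $L_+$ on radial functions. It is at least one by \eqref{eq:range}. We call $Q$ \emph{single-peaked} if $Q(0)>1$ and $\{|Q|\ge1\}$ is an interval $[0,r_1]$.

Expanding $\int_0^\infty(u''+\sqrt2u'+u)^2dx\ge0$ gives the sharp inequality
\begin{equation}\label{eq:flat}
 \int_0^\infty(u''^2+u^2)\,dx\ge\sqrt2\,u(0)^2+2u(0)u'(0)+\sqrt2\,u'(0)^2 .
\end{equation}

\begin{lem}[Moving the weight]\label{lem:weight}
Let $u$ decay exponentially with its derivatives, and let $u'(R)=0$, $R>0$.
\begin{enumerate}[(i)]
\item For any constant $w>0$, $\int_R^\infty(u_2^2+wu^2)\,ds\ge\sqrt2\,w^{3/4}R^{d-1}u(R)^2$.
\item Translating $u|_{[R,\infty)}$ towards the origin in the variable $s$ does not increase $\int u_2^2\,ds$.
\end{enumerate}
\end{lem}

\pf Regard $\kappa$ and $u$ as functions of $s$, and let $s_R=R^d/d$. For $\tau>0$ and $\lambda\ge0$ put
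\[
 \Psi(\sigma)=\kappa(\tau+\lambda\sigma)\,\dot u(s_R+\sigma),\qquad I(\tau,\lambda)=\int_0^\infty\Psi'^2d\sigma .
\]
Then $\Psi(0)=0$ and $I(s_R,1)=\int_R^\infty u_2^2\,ds$. The derivative of $\Psi$ in either parameter has the form $\zeta\Psi$, so that of $I/2$ is $\int(\zeta\Psi'^2-\frac12\zeta''\Psi^2)\,d\sigma$.

For the parameter $\lambda$, the function $\zeta=\gamma\sigma/(\tau+\lambda\sigma)$ is nonnegative and concave. Hence $I(s_R,1)\ge I(s_R,0)=\kappa(s_R)^2\int\ddot u^2ds$, and (i) follows by rescaling \eqref{eq:flat}. For the parameter $\tau$ at $\lambda=1$, we have $\zeta=\gamma/t$ with $t=\tau+\sigma$. The derivative equals $\gamma\int t^{-1}(\Psi'-\Psi/t)^2d\sigma\ge0$, which proves (ii).
\qed

\begin{lem}\label{lem:basic}
Let $Q$ be a radial solution.
\begin{enumerate}[(i)]
\item $\max|Q|>1$. If $Q\ge1$ on $[0,R]$, then $Q_2(0)<0$ and $Q_1<0$ on $(0,R]$.
\item If $R>0$ and $Q'(R)=0$, then $Q_2(R)^2\ge2F(Q(R))$, with strict inequality if $d>1$. If $d\ge2$, then $|Q(0)|>a_*$.
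\end{enumerate}
\end{lem}

\pf The first claim follows from $\int Q_2^2\,ds=-\int W_-Q^2ds$. By \eqref{eq:sys}, the region $\{Q_0\ge1,\ Q_1,Q_2,Q_3\ge0\}$ is forward invariant, so $Q$ never enters it. If $Q\ge1$ on $[0,R]$, then $Q_3\ge0$ there, and $Q_1$ is convex in $s$ with $Q_1(0)=0$. Thus $Q_1(r)\ge0$ at some $r\in(0,R]$ would give $Q_2(r)\ge0$. This proves (i).

For (ii), let $w=Q'/r$ and
\begin{equation}\label{eq:energy}
 \mathcal E=Q'Q_2'-\tfrac12Q_2^2+F(Q)+2(d-1)wQ_2-d(d-1)w^2 .
\end{equation}
Using $Q_2=rw'+d\,w$, we find $\mathcal E'=2(d-1)r\,w'^2$. Hence $\mathcal E=0$ if $d=1$, and $\mathcal E<0$ if $d>1$. Now evaluate $\mathcal E$ at $R$, and note that $\mathcal E(0)=F(Q(0))+\frac{d-2}{2d}Q_2(0)^2$.
\qed

\medskip
The next lemma is in the spirit of Leighton--Nehari \cite{LN}.

\begin{lem}[Decaying solutions]\label{lem:decay}
Let $R>0$, and let $W$ be continuous on $[R,\infty)$, positive on $(R,\infty)$, and tend to $1$. For $r\ge R$, the decaying solutions of $\Delta^2u+Wu=0$ are parametrized by their data $(u_0,u_1)(r)$. Each minimizes $\int_r^\infty(u_2^2+Wu^2)\,ds$ among functions with the same data, and
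\begin{equation}\label{eq:DtN}
 \int_r^\infty(u_2h_2+Wuh)\,ds=(h_0u_3-h_1u_2)(r),\qquad
 \binom{u_3}{-u_2}=\Lambda(r)\binom{u_0}{u_1}
\end{equation}
for all $h$ of finite energy. The matrix $\Lambda=(\Lambda_{jk})_{j,k=0,1}$ is symmetric and positive definite, and
\begin{equation}\label{eq:L01}
 \Lambda_{01}(r)=\int_r^\infty\frac{\Lambda_{00}}\kappa\exp\Big(-\int_r^{\,\cdot}\Lambda_{11}\,ds\Big)ds>0 .
\end{equation}
If $u\ne0$, then as $r$ increases the signs of $(u_0,u_1,u_2,u_3)$ run through
\begin{equation}\label{eq:cycle}
\begin{gathered}
 (0,+,-,+),\quad(+,+,-,+),\quad(+,0,-,+),\quad(+,-,-,+),\\
 (+,-,0,+),\quad(+,-,+,+),\quad(+,-,+,0),\quad(+,-,+,-),
\end{gathered}
\end{equation}
then through the opposite patterns, and so on cyclically without end.
\end{lem}

\pf Minimization gives existence. Integration by parts gives \eqref{eq:DtN}, and hence uniqueness, symmetry and definiteness. The space of decaying solutions approaches that of $u''''+u=0$ as $r\to\infty$. So by \eqref{eq:flat},
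\begin{equation}\label{eq:asym}
 r^{1-d}\Lambda_{00}\to\sqrt2,\qquad\Lambda_{01}\to1,\qquad r^{d-1}\Lambda_{11}\to\sqrt2 .
\end{equation}
Differentiating $-u_2=\Lambda_{01}u_0+\Lambda_{11}u_1$ gives $-\dot\Lambda_{01}=\Lambda_{00}/\kappa-\Lambda_{11}\Lambda_{01}$. Integration from infinity yields \eqref{eq:L01}.

The entries and the determinant of $\Lambda$ are positive. Hence \eqref{eq:cycle} lists the patterns obtained as $(u_0,u_1)$ turns from $(0,1)$ through $(1,0)$ towards $(0,-1)$. By \eqref{eq:sys}, each zero is crossed in the stated direction. In each pattern without zeros some $|u_j|$ increases, so that pattern cannot persist.
\qed

\medskip
The following argument goes back to Gantmacher--Krein \cite{GK}.

\begin{lem}[Oscillation]\label{lem:osc}
Let $W$ be continuous, negative on $[0,r_0)$, positive on $(r_0,\infty)$, and tend to $1$. Consider $L=\Delta^2+W$ on radial functions.
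\begin{enumerate}[(i)]
\item If $\ker L$ contains a function that is positive on $[0,r_0]$, then it spans $\ker L$, and $L\ge0$.
\item If $L$ has exactly one negative eigenvalue and $\ker L\ne\{0\}$, then some $\psi\in\ker L$ changes sign exactly once in $(0,r_0)$.
\end{enumerate}
\end{lem}

\pf Let $m=\max(-W,0)$ and $Kh=(L+m)^{-1}(mh)$. This is a positive definite compact operator on $L^2((0,r_0),m\,ds)$. The number of its eigenvalues above $1$ is the number of negative eigenvalues of $L$, and $\ker(K-1)$ corresponds to $\ker L$. Let $Z$ count sign changes in $(0,r_0)$. We claim that
\begin{equation}\label{eq:VD}
 Z(Kh)\le Z(h)
\end{equation}
if $h$ is continuous, vanishes on no interval, and has $Z(h)<\infty$.

Let $u=Kh$. On $(0,r_0)$ we have $\dot u_3=mh$. So no $u_j$ vanishes on an interval, and each has finitely many sign changes. Put $\iota_j=1$ if $u_j$ and $u_{j+1}$ have opposite signs just to the left of $r_0$, and $\iota_j=0$ otherwise. Rolle's theorem and $u_1(0)=u_3(0)=0$ give
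\begin{align*}
 Z(u_3)&\le Z(h),& Z(u_2)&\le Z(u_3)+1-\iota_2,\\
 Z(u_1)&\le Z(u_2)-\iota_1,& Z(u_0)&\le Z(u_1)+1-\iota_0 .
\end{align*}
On $[r_0,\infty)$, $u$ is a decaying solution of $Lu=0$. If it is nonzero there, then $\iota_0+\iota_1+\iota_2\ge2$ by \eqref{eq:cycle}. Otherwise all $u_j(r_0)$ vanish, and all $\iota_j$ equal $1$. This proves \eqref{eq:VD}.

Since $\langle Kh,h\rangle>0$, it follows that $K$ preserves nonnegativity. Thus the positive and negative parts of a top eigenfunction also lie in the top eigenspace. Eigenfunctions solve a linear ODE and cannot vanish on an interval. Hence the top eigenvalue is simple, with an eigenfunction $\phi>0$ a.e. This gives (i).

In case (ii), $1$ is the top eigenvalue of $K$ on $\phi^\perp$. Consider the functions $h=g\phi\perp\phi$ with $g$ continuous and strictly increasing. They span a dense subspace of $\phi^\perp$, so one of them has a nonzero projection $\psi$ on $\ker(K-1)$. Then $K^jh\to\psi$, and $Z(\psi)\le1$ by \eqref{eq:VD}. Equality holds because $\psi\perp\phi$.
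\qed

\medskip
Finally, the spherical harmonics of degree $\ell$ have eigenvalue $k_\ell=\ell(\ell+d-2)$. For a profile $h$, put $\mathcal C(h)=\int_0^\infty r^{-4}h^2ds$. Integration by parts and Hardy's inequality give
\begin{equation}\label{eq:sector}
\begin{gathered}
 \int_0^\infty\Big(\Delta h-\frac k{r^2}h\Big)^2ds=\int_0^\infty h_2^2\,ds+2k\,\mathcal B(h)+k^2\mathcal C(h),\\
 \mathcal B(h)=\int_0^\infty\frac{h'^2}{r^2}\,ds+(d-4)\mathcal C(h)\ge\frac{d(d-4)}4\,\mathcal C(h).
\end{gathered}
\end{equation}
This holds for smooth compactly supported $h=O(r^2)$, and for all $H^2$ profiles if $d\ge5$.

\section{Variational analysis}\label{sec:var}

In this section $d\ge2$ is an integer. If $Q$ is a real ground state, then for all $u\in H^2\setminus\{0\}$,
\begin{gather}
 A(u)+M(u)\ge N(Q)^{1-2/q}N(u)^{2/q},\label{eq:Sob}\\
 \frac{N(u)}{N(Q)}\le\Big(\frac{A(u)}{A(Q)}\Big)^\alpha\Big(\frac{M(u)}{M(Q)}\Big)^\beta,\label{eq:Wei}\\
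 \langle L_+u,u\rangle\ge0\quad\text{if }u\perp|Q|^{p-1}Q.\label{eq:second}
\end{gather}
Here \eqref{eq:Wei} is \eqref{eq:Sob} optimized over dilations, and \eqref{eq:second} is its second variation. For a real radial ground state the same holds for radial $u$. In particular, its index is one.

We first apply the averaging of Lawson--Simons \cite{LSi} and Xin \cite{X}, in which the second variation is summed over the conformal vector fields of a sphere.

\begin{lem}[Symmetry]\label{lem:sym}
If $d\ge5$, every real ground state is radial about some point.
\end{lem}

\pf Put the origin at a minimum of $y\mapsto\int|x-y||Q|^qdx$, so that $\int\frac x{|x|}|Q|^qdx=0$. Let $\Omega_{ij}=x_i\pt_j-x_j\pt_i$ and $v^j=\sum_i\frac{x_i}{|x|}\Omega_{ij}Q\in H^2$. The $v^j$ are the components of the spherical gradient $\nabla_{\mathbb S}Q$. Therefore
\[
 \int|Q|^{p-1}Q\,v^jdx=\frac{d-1}q\int\frac{x_j}{|x|}|Q|^qdx=0,\qquad \sum_j(v^j)^2=\sum_{i<j}(\Omega_{ij}Q)^2 .
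\]
Since $L_+\Omega_{ij}Q=0$, \eqref{eq:second} gives
\begin{equation}\label{eq:LS}
 0\le\sum_j\langle L_+v^j,v^j\rangle=\sum_jA(v^j)-\sum_{i<j}A(\Omega_{ij}Q).
\end{equation}
The right side is an $O(d)$-invariant quadratic form in $Q$, so it is diagonal in spherical harmonics.

Consider a component $h(r)Y$, where $Y$ is normalized and has degree $\ell\ge1$. Let $k=k_\ell$ and $m=2\ell+d-2$. The vector $\nabla_{\mathbb S}Y$ is the sum of parts of degree $\ell+1$ and $\ell-1$, whose squared norms are $k\ell/m$ and $k(\ell+d-2)/m$. Also $k_{\ell\pm1}-k=1\pm m$ and $m^2=4k+(d-2)^2$. By \eqref{eq:sector}, this component contributes
\begin{multline*}
 k\Big[-2(d-3)\mathcal B(h)+\big((d-3)^2-2(d-5)k\big)\mathcal C(h)\Big]\\
 \le-\frac k2(d-3)(d^2-6d+6)\,\mathcal C(h)
\end{multline*}
to \eqref{eq:LS}. For $d\ge5$ this is negative unless $h=0$.
\qed

\begin{prop}[Single peak]\label{prop:peak}
Every real radial ground state is single-peaked, up to sign.
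\end{prop}

\pf By Lemma \ref{lem:basic}(i), it suffices to exclude a critical point $R>0$ with $|Q(R)|\ge1$. Suppose that there is one, and put
\[
 U(r)=\int_r^R|Q'|\,dr',\qquad 0\le r\le R .
\]
Since $U_1=-|Q_1|$, we have $|\Delta U|=|\Delta Q|$ a.e. Also $U(R)=U'(R)=0$.

\medskip
{\bf Case 1:} $d\ge4$. We may assume $c=Q(R)\ge1$. Define $\tilde Q=c+U$ on $[0,R]$ and $\tilde Q=Q$ elsewhere. Then $A(\tilde Q)=A(Q)$, and $\tilde Q\ge c+|Q-c|$ on $[0,R]$. Moreover $\tilde Q\not\equiv Q$ by Lemma \ref{lem:basic}(i).

The function $F'(c+\xi)+F'(c-\xi)$ is nonpositive at $\xi=0$ and strictly decreasing for $\xi>0$. So $F(c+\xi)<F(c-\xi)$ for $\xi>0$. As $F$ is strictly decreasing on $[1,\infty)$, we get $\int F(\tilde Q)<\int F(Q)$. By \eqref{eq:Poh}, this means
\[
 \frac{N(\tilde Q)}{N(Q)}>1+\beta\Big(\frac{M(\tilde Q)}{M(Q)}-1\Big).
\]
Since $\beta\le1$ for $d\ge4$, this contradicts \eqref{eq:Wei}.

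\medskip
{\bf Case 2:} $d=2,3$. By Lemma \ref{lem:basic}(ii), we may assume $Q(0)>a_*$. Let $R_1$ be the first positive critical point and $m=Q(R_1)$. By Lemma \ref{lem:basic}(i), $Q$ decreases on $[0,R_1]$ and $m<1$. We claim that $m<0$.

Suppose $m\ge0$. Then $Q_2(R_1)>0$ by Lemma \ref{lem:basic}(ii). So there is a next critical point $R_2$, and $c=Q(R_2)>m$. Define two $H^2$ functions by
\[
 g=(Q-m)1_{r<R_1},\qquad h=(Q-m)1_{R_1<r<R_2}+(1-m/c)Q1_{r\ge R_2}.
\]
On $[0,R_2]\setminus\{R_1\}$, the strict concavity of $F'$ on $[0,\infty)$ gives
\[
 L_+(Q-m)=-F'(Q)+F''(Q)(Q-m)<-F'(m)\le0 .
\]
Hence $\langle L_+g,g\rangle<0$. Next we have
\[
 cQ_3(R_2)=\int_{R_2}^\infty(Q_2^2+Q^2-|Q|^q)\,ds>0 .
\]
To see the sign, translate $Q|_{[R_2,\infty)}$ as in Lemma \ref{lem:weight}(ii), extend it by a constant on the remaining ball, and let that ball shrink. Then apply \eqref{eq:Sob}, noting that $\int_{|x|>R_2}|Q|^q<N(Q)$. Integration by parts and $W_+\le W_-$ now give
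\[
 \int_0^\infty(h_2^2+W_+h^2)\,ds<\Big(-(c-m)+\frac{(c-m)^2}c\Big)Q_3(R_2)\le0 .
\]
As $gh=0$, the index is at least two. This contradiction proves the claim.

Consequently $Q$ vanishes in $(0,R)$, and $U(0)>a_*+1$. We show that this makes the dilation-invariant quantity $\Xi=A(Q)^{d/4}M(Q)^{1-d/4}$ too large. By \eqref{eq:Poh},
\[
 M(Q)/N(Q)=1-\tfrac d4+\tfrac d4\cdot\tfrac2q\ge(2/q)^{d/4}.
\]
Therefore \eqref{eq:Wei} with $u=e^{-|x|^2/2}$ yields
\begin{equation}\label{eq:gauss}
 \Xi\le\pi^{d/2}\Big(\frac{d(d+2)}4\Big)^{d/4}a_*^{3d/2}.
\end{equation}
Dilate $Q$, and with it $U$ and $R$, so that $A=M=\Xi$. Let $E$ be the fundamental solution of $\Delta$, and let $\bar E$ be its mean on the ball $B_R$. Then
\[
 U(0)=\int_{B_R}(E-\bar E)\Delta U\,dx,\qquad \int_{B_R}(E-\bar E)^2dx=\frac{R^{4-d}}{16\pi}.
\]
Thus $\int_{B_R}|\Delta Q|^2\ge16\pi(a_*+1)^2R^{d-4}$.

If $d=2$, Lemma \ref{lem:weight}(i) applied outside $B_R$ gives
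\[
 2\Xi\ge64\pi R^{-2}+2\sqrt2\pi R\ge3\cdot128^{1/3}\pi>47 .
\]
But \eqref{eq:gauss} gives $\Xi\le\sqrt2\pi e^{3/2}<20$. If $d=3$, we apply \eqref{eq:flat} to $rQ$ on $[R,\infty)$ and get
\[
 2\Xi\ge\frac{16\pi(a_*+1)^2}R+4\pi(\sqrt2R^2+2R+\sqrt2)\ge16\pi(2+2\sqrt2)^{1/2}(a_*+1).
\]
So $\Xi/(a_*+1)>55$. But \eqref{eq:gauss} gives $\Xi/(a_*+1)\le15.01\,e^{9/4}/(\sqrt e+1)<54$. Both cases are contradictory.
\qed

\section{Analysis of the tails}\label{sec:tail}

From now on $d\ge1$ is real and $Q$ is single-peaked. On $(0,r_1]$ we have $Q_3>0$, and $Q_1<0$ by Lemma \ref{lem:basic}. Also $Q_2(0)<0$. On $[r_1,\infty)$, Lemma \ref{lem:decay} applies with $W=W_-$. Hence the first positive zeros $z_j$ of the $Q_j$ satisfy
\begin{equation}\label{eq:order}
 z_2<z_3<z_0<z_1,\qquad r_1<z_3,
\end{equation}
and $z_j$ is the only zero of $Q_j$ in $(0,z_1]$. Put
\[
 b=\max_{r\ge z_0}|Q|,\qquad \delta=\frac{(p-1)b^{p-1}}{1-b^{p-1}},\qquad n=-Q_3(z_0)=\int_{z_3}^{z_0}W_-Q\,ds .
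\]
Then $0\le D\le\delta W_-$ on $[z_0,\infty)$.

\begin{lem}[Size of the tail]\label{lem:size}
We have $b<1/3$, and $b<1/5$ if $p\le2$. Moreover,
\begin{equation}\label{eq:delta}
 \delta\le\frac58,\qquad \int_{z_3}^{z_0}DQ\,ds\ge\delta n .
\end{equation}
In particular, $W_+$ has exactly one zero $r_0$, and $r_1<r_0<z_0$.
\end{lem}

\pf The value $b$ is attained at a zero of $Q_1$. For the moment, let $z_1$ denote that zero, let $z_3<z_0$ be the zeros of $Q_3,Q_0$ just before it, and choose the sign so that $Q(z_1)=-b$. Let $c=Q(z_3)<1$ and $n=-Q_3(z_0)$. We will see that $c>b$, so these are in fact the zeros in \eqref{eq:order}.

On $(z_3,z_1)$, $Q_2$ is positive and decreasing. Thus $-Q_1$ and $1/\kappa$ are positive, nonincreasing and convex in $s$, and so is their product $y=-\dot Q$. Since $y(z_1)=0$, comparison with a tangent line gives $Q+b\ge y^2/(2|\dot y|)$. This says that $y^2/(Q+b)$ is nonincreasing in $s$. Taking $\xi=Q$ as the variable, we obtain
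\[
 |ds|=\frac{\vartheta(\xi)}{\sqrt{\xi+b}}\,|d\xi|,\qquad \vartheta\text{ nonincreasing},\qquad \vartheta(-b)=\Big(\frac\kappa{2Q_2}\Big)^{1/2}(z_1).
\]
Let $w=1-b^{p-1}$. Lemma \ref{lem:basic}(ii) gives $Q_2(z_1)\ge w^{1/2}b$. By \eqref{eq:DtN} and Lemma \ref{lem:weight}(i),
\[
 -Q_3(z_1)\ge\sqrt2\,w^{3/4}\kappa(z_1)^{1/2}b\ge2wb^{3/2}\vartheta(-b)\ge2\sqrt b\,F'(b)\vartheta(0).
\]
Now $n$ is the mass of $d\mu=\vartheta(\xi)F'(\xi)(\xi+b)^{-1/2}d\xi$ on $(0,c)$. So it is also the mass of $d\mu_0=\vartheta(0)F'(\xi)(\xi+b)^{-1/2}d\xi$ on $(0,c_0)$ for some $c_0\le c$. On the other hand, $n=\int_{z_0}^{z_1}F'(|Q|)\,ds-Q_3(z_1)$. Hence $G=F'$ satisfies
\begin{equation}\label{eq:lever}
 \int_0^{c_0}\frac{G(\xi)}{\sqrt{\xi+b}}\,d\xi\ge\int_0^b\frac{G(\xi)}{\sqrt{b-\xi}}\,d\xi+2\sqrt b\,G(b).
\end{equation}
In particular $c\ge c_0>b$.

The difference of the two sides of \eqref{eq:lever} integrates $G$ against a measure that is negative on $(0,b]$ and positive on $(b,c_0)$. So \eqref{eq:lever} holds whenever $G/F'$ is positive and nondecreasing. The choice $G=\xi$ gives $(x-2)\sqrt{x+1}\ge3$ for $x=c_0/b$. Hence $c_0>3b$ and $b<1/3$. If $p\le2$ we may take $G=\xi-\xi^2$, and $\xi+b\ge2\sqrt{\xi b}$ gives
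\[
 \tfrac{10}3b^{3/2}(1-b)\le\tfrac{16}{77}(4b)^{-1/4}.
\]
Thus $b^{7/4}(1-b)<0.045$. This function exceeds $0.047$ on $[1/5,1/3]$, so $b<1/5$. It follows that $\delta\le1/\log5<5/8$ for $p\le2$, and $\delta\le(p-1)/(3^{p-1}-1)\le1/2$ for $p\ge2$.

Finally, $j=D/W_--\delta$ is an increasing function of $\xi\in(0,1)$. The measures $\mu$ and $\mu_0$ have equal mass, and $\mu\le\mu_0$ on $(0,c_0)$. Hence
\[
 \int_{z_3}^{z_0}DQ\,ds-\delta n=\int j\,d\mu\ge\int j\,d\mu_0
 =\frac{(p-1)\vartheta(0)}{1-b^{p-1}}\int_0^{c_0}\frac{(\xi^{p-1}-b^{p-1})\xi}{\sqrt{\xi+b}}\,d\xi .
\]
The last integral is positive, because $c_0>3b$, $x^{p-1}-1\ge(p-1)\log x$, and
\[
 \int_0^3\frac{x\log x}{\sqrt{x+1}}\,dx\ge-\frac14+\frac12\int_1^3x\log x\,dx>0 . \qed
\]

The next lemma compares the decaying solutions of two equations. It requires no monotonicity of the potentials.

\begin{lem}[Comparison of tails]\label{lem:two}
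Let $W_\pm$ be any two potentials as in Lemma \ref{lem:decay}. Suppose that $D=W_--W_+$ satisfies $0\le D\le\delta W_-$ with $\delta\le5/8$. Let $\Lambda^\pm$ be the corresponding matrices, let $e_0^\pm,e_1^\pm$ be the decaying solutions with data $(1,0)$ and $(0,1)$ at $r$, and put
\[
 \Gamma_{jk}(r)=\int_r^\infty\Delta e_j^+\,\Delta e_k^-\,ds .
\]
Then for every $r\ge R$,
\[
 \Gamma_{01}\ge0,\qquad 0\le\Gamma_{11}\le\Lambda_{11}^+\le\Lambda^-_{11},\qquad \Lambda_{01}^+\ge(1-\delta)\Lambda_{01}^- .
\]
\end{lem}

\pf The minimizing property gives $(1-\delta)\Lambda^-\le\Lambda^+\le\Lambda^-$ as quadratic forms. With \eqref{eq:L01}, this proves the last inequality. By \eqref{eq:DtN},
\begin{equation}\label{eq:B}
 \int_r^\infty W_\pm e_j^+e_k^-\,ds=\Lambda^\pm_{jk}-\Gamma_{jk}.
\end{equation}
If $u=e_j^-$ and $\chi=e_j^+-u$, then $\chi$ has zero data and $(\Delta^2+W_+)\chi=Du$. Hence, with all integrals over $(r,\infty)$,
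\begin{equation}\label{eq:chi}
 \int(\chi_2^2+W_+\chi^2)\,ds=\int Du\chi\,ds,\qquad \int W_-u\chi\,ds=-\int u_2\chi_2\,ds .
\end{equation}

{\bf Step 1:} $\Gamma_{11}\le\Lambda^+_{11}$. Take $j=1$. By \eqref{eq:B} and \eqref{eq:chi},
\[
 \Lambda_{11}^+-\Gamma_{11}=\int W_+u(u+\chi)\,ds\ge\int\big(W_+u^2+(W_+-D)u\chi+W_+\chi^2\big)ds .
\]
The integrand is nonnegative because $0\le D\le3W_+$.

\medskip
{\bf Step 2:} $\Gamma_{00}\ge0$. Take $j=0$, and set $X=\int u_2^2\,ds$ and $Y=\int\chi_2^2\,ds$. Since $\Gamma_{00}\ge X-\sqrt{XY}$, it suffices to prove $Y\le X$.

Let $\rho$ be the first zero of $u_3$ after $r$, and let $l=\int_r^\rho ds$. By \eqref{eq:cycle}, $u$ and $u_3$ are positive on $(r,\rho)$. Put $\mu=u_2(\rho)$ and $\sigma=\mu-u_2$. As $\dot\sigma=-u_3/\kappa$, the function $\sigma$ is decreasing and convex in $s$ on this interval, and it vanishes at $\rho$. Let $\bar\sigma$ be its mean. Let $\tilde\sigma$ be the affine function of $s$ that has the same mean and vanishes at $\rho$. By convexity, $\sigma-\tilde\sigma$ is first nonnegative and then nonpositive, so $\int_r^\rho(\sigma-\tilde\sigma)\tilde\sigma\,ds\ge0$. It follows that $\int_r^\rho\sigma^2ds\ge\int_r^\rho\tilde\sigma^2ds=\frac43l\bar\sigma^2$. Now
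\[
 X\ge\int_r^\rho(\sigma-\mu)^2ds=l(\bar\sigma-\mu)^2+\int_r^\rho\sigma^2ds-l\bar\sigma^2 .
\]
This gives both $X\ge\frac14\int_r^\rho\sigma^2ds$ and
\[
 X\ge l(\bar\sigma-\mu)^2+\tfrac13l\bar\sigma^2\ge2l\mu(\bar\sigma-\mu)=-2(u_1u_2)(\rho).
\]
By \eqref{eq:DtN} at $\rho$, we have shown that
\begin{equation}\label{eq:twobounds}
 \int_r^\rho\sigma^2ds\le4X,\qquad \int_\rho^\infty W_-u^2ds\le\frac X2 .
\end{equation}

Let $\tilde\chi$ have zero data at $r$ and solve $\Delta\tilde\chi=|\chi_2|$. Then $|\chi|\le\tilde\chi$. Since $\Delta\sigma=W_-u$ and $\sigma(\rho)=\sigma'(\rho)=0$,
\begin{equation}\label{eq:first}
 \int_r^\rho W_-|u\chi|\,ds\le\int_r^\rho\tilde\chi\,\Delta\sigma\,ds=\int_r^\rho\sigma|\chi_2|\,ds\le2\sqrt{XY}.
\end{equation}
We have $|D-\frac\delta2W_-|\le\frac\delta2W_-$, so \eqref{eq:chi} implies
\[
 Y\le\frac\delta2\sqrt{XY}+\int W_-\Big(\frac\delta2|u\chi|-(1-\delta)\chi^2\Big)ds .
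\]
On $(r,\rho)$ we use \eqref{eq:first}. On $(\rho,\infty)$ we maximize the integrand in $\chi$ and use \eqref{eq:twobounds}. The result is
\[
 Y\le\frac{3\delta}2\sqrt{XY}+\frac{\delta^2}{32(1-\delta)}X\le\frac{15}{16}\sqrt{XY}+\frac1{16}X .
\]
Hence $Y\le X$.

\medskip
{\bf Step 3:} the remaining entries. For fixed decaying solutions $u^\pm$, we have $\int_r^\infty u_2^+u_2^-\,ds=\sum_{j,k=0}^1\Gamma_{jk}u_j^+u_k^-$. Differentiating this by means of \eqref{eq:sys} and \eqref{eq:DtN}, we obtain
\begin{align*}
 -\dot\Gamma_{01}+\Lambda_{11}^-\Gamma_{01}&=\Gamma_{00}/\kappa+\Lambda_{01}^+(\Lambda_{11}^--\Gamma_{11}),\\
 -\dot\Gamma_{10}+\Lambda_{11}^+\Gamma_{10}&=\Gamma_{00}/\kappa+\Lambda_{01}^-(\Lambda_{11}^+-\Gamma_{11}),\\
 -\dot\Gamma_{11}+(\Lambda_{11}^++\Lambda_{11}^-)\Gamma_{11}&=(\Gamma_{01}+\Gamma_{10})/\kappa+\Lambda_{11}^+\Lambda_{11}^- .
\end{align*}
Since $\Gamma_{jk}^2\le\Lambda^+_{jj}\Lambda^-_{kk}$, \eqref{eq:asym} allows us to integrate these equations from infinity without boundary terms. By Steps 1 and 2, the first two right sides are nonnegative for every $r$. So $\Gamma_{01},\Gamma_{10}\ge0$. The third equation then gives $\Gamma_{11}\ge0$.
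\qed

\begin{cor}\label{cor:tail}
Let $\psi$ be a decaying solution of $L_+\psi=0$ with $\psi(z_0)\ge0$. Then
\begin{equation}\label{eq:T1}
 \int_{z_0}^\infty W_-\psi Q\,ds\ge-n\psi(z_0)-Q_2(z_0)\max\{\psi_1(z_0),0\}.
\end{equation}
If in addition $\psi_1(z_0)\le0$, then
\begin{equation}\label{eq:T2}
 \int_{z_0}^\infty D\psi Q\,ds\ge-\delta n\,\psi(z_0).
\end{equation}
\end{cor}

\pf Lemma \ref{lem:two} applies at $r=z_0$ by \eqref{eq:delta}. Evaluate everything at $z_0$. We have $Q=-\Phi e_1^-$ with $\Phi>0$, so $n=\Phi\Lambda_{01}^-$ and $Q_2=\Phi\Lambda_{11}^-$. By \eqref{eq:B}, the two integrals equal
\[
 -\Phi\sum_{j=0}^1\psi_j(\Lambda^-_{j1}-\Gamma_{j1})\qquad\text{and}\qquad-\Phi\sum_{j=0}^1\psi_j(\Lambda^-_{j1}-\Lambda^+_{j1}),
\]
respectively. The claims now follow from Lemma \ref{lem:two}.
\qed

\section{Nondegeneracy}\label{sec:nondeg}

\begin{prop}[Radial nondegeneracy]\label{prop:nondeg}
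If $Q$ is single-peaked and has index one, then $L_+$ has no radial kernel.
\end{prop}

\pf Suppose otherwise. By Lemmas \ref{lem:size} and \ref{lem:osc}, there are a nonzero $\psi\in\ker L_+$ and $r_*\in(0,r_0)$ with $\psi\le0$ on $[0,r_*]$ and $\psi\ge0$ on $[r_*,r_0]$. By \eqref{eq:range},
\begin{equation}\label{eq:orth}
 \int_0^\infty W_-\psi Q\,ds=\int_0^\infty D\psi Q\,ds=0 .
\end{equation}

We first determine the shape of $\psi$. On $(0,r_0)$ we have $\dot\psi_3=|W_+|\psi$. So $\psi_3$ is negative on $(0,r_*]$ and increasing on $(r_*,r_0)$. It follows that $\psi_2(0)>0$, since otherwise $\psi$ would decrease strictly on $(0,r_*)$. If $\psi_3(r_0)\le0$, then \eqref{eq:cycle} gives $\psi_1(r_0)<0<\psi_2(r_0)$. But in that case $\psi_2$ is decreasing, and hence positive, on $(0,r_0)$, which forces $\psi_1(r_0)>0$. Thus $\psi_3(r_0)>0$. The pattern $(0,+,-,+)$ at $r_0$ is impossible, so $\psi(r_0)>0$.

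Let $\rho_3<\rho_0$ be the first zeros of $\psi_3$ and $\psi_0$ after $r_0$. On $[0,\rho_3]$, $\psi_2$ first decreases and then increases, and it is positive at both ends. Also $\psi_1<0$ on $[\rho_3,\rho_0]$. Therefore there are $0<\rho_2<\rho_1<\rho_0$ with $r_*<\rho_1$ such that
\begin{itemize}
\item $\psi<0$ on $[0,r_*)$ and $\psi>0$ on $(r_*,\rho_0)$;
\item $\psi_1>0$ on $(0,\rho_1)$ and $\psi_1<0$ on $(\rho_1,\rho_0]$;
\item $\psi_2$ is positive and decreasing on $(0,\rho_2)$, and negative on $(\rho_2,\rho_1]$.
\end{itemize}

Put $P(r)=\int_0^r\psi_1Q_3\,\kappa^{-1}ds$. Integration by parts gives
\begin{equation}\label{eq:P}
 \int_0^rW_-\psi Q\,ds=P(r)-(\psi Q_3)(r),\qquad P(r)=(\psi_1Q_2)(r)-\int_0^r\psi_2Q_2\,ds .
\end{equation}
We claim that
\begin{equation}\label{eq:Ppos}
 P(r)>\max\{0,(\psi_1Q_2)(r)\}\qquad\text{for }0<r\le\min\{\rho_1,z_0\}.
\end{equation}
For $r\le z_2$ this is clear from \eqref{eq:order}. For $r>z_2$ we must show $\int_0^r\psi_2Q_2\,ds<0$. If $\rho_2\le z_2$, the integral over $(0,z_2)$ equals $-P(z_2)<0$, and the integrand is negative on $(z_2,r)$. If $\rho_2>z_2$, let $t=\min\{\rho_2,r\}$. Then
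\[
 \int_0^t\psi_2Q_2\,ds=(\psi_2Q_1)(t)-\int_0^tQ_1\dot\psi_2\,ds<0,
\]
and the integrand is negative on $(t,r)$. This proves \eqref{eq:Ppos}.

Now let $\mu=\max\{1,Q(r_*)^{p-1}\}$ and
\[
 \omega=1-\mu^{-1}|Q|^{p-1}=W_-+\nu D,\qquad \nu=\frac{1-\mu^{-1}}{p-1}\ge0 .
\]
Then $\omega\ge0$ on $[r_*,\infty)$. Also $\int_0^{r_*}\omega\psi Q\,ds>0$. Indeed, the integrand is positive if $\mu>1$, and the integral is $P(r_*)$ if $\mu=1$. Thus
\begin{equation}\label{eq:core}
 \int_0^r\omega\psi Q\,ds>0\qquad\text{for }r_*\le r\le\min\{\rho_0,z_0\}.
\end{equation}
We contradict \eqref{eq:orth} in each of three cases.

\medskip
{\bf Case 1:} $\rho_0\ge z_0$ and $\rho_1\ge z_3$. If $\rho_1<z_0$, then $\psi_1Q_3\ge0$ on $(\rho_1,z_0)$, so $P(z_0)\ge P(\rho_1)>0$. If $\rho_1\ge z_0$, we use \eqref{eq:Ppos} at $z_0$. In either case \eqref{eq:P} gives
\[
 \int_0^{z_0}W_-\psi Q\,ds>n\psi(z_0)+Q_2(z_0)\max\{\psi_1(z_0),0\}.
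\]
Adding \eqref{eq:T1}, we get $\int_0^\infty W_-\psi Q\,ds>0$.

\medskip
{\bf Case 2:} $\rho_0\ge z_0$ and $\rho_1<z_3$. Now $\psi$ decreases on $[z_3,z_0]$. By \eqref{eq:delta} and Corollary \ref{cor:tail},
\[
 \int_{z_3}^{z_0}\omega\psi Q\,ds\ge(1+\nu\delta)n\,\psi(z_0)\ge-\int_{z_0}^\infty\omega\psi Q\,ds .
\]
With \eqref{eq:core} at $r=z_3$, we get $\int_0^\infty\omega\psi Q\,ds>0$.

\medskip
{\bf Case 3:} $\rho_0<z_0$. On $[0,\rho_0]$, the ratio $\psi/Q$ has a positive maximum at some $R\in(r_*,\rho_0)$. Normalize this maximum to be $1$, and put $\eta=\psi-Q$. Then $\eta(R)=\eta'(R)=0$, $\eta\le0$ on $[0,\rho_0]$, and $L_+\eta=DQ$. The quadratic form of $L_+$ at $\eta1_{r<R}$ is $\int_0^RDQ\eta\,ds<0$. Since the index is one, the form is nonnegative at $\eta1_{r>R}$, that is,
\[
 \int_R^\infty DQ\eta\,ds=\int_R^\infty(\eta_2^2+W_+\eta^2)\,ds\ge0 .
\]
As $\omega=W_++(1+\nu)D$, we deduce
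\[
 \int_R^\infty\omega\psi Q\,ds\ge\int_R^\infty\big(\omega Q^2+W_+\eta(Q+\eta)\big)ds .
\]
For $R<r<r_0$ we have $W_+<0$ and $\eta\le0\le Q+\eta$, so the integrand is nonnegative. For $r>r_0$ it is at least $(\omega-\frac14W_+)Q^2\ge\frac34W_+Q^2$. With \eqref{eq:core} at $r=R$, we again get $\int_0^\infty\omega\psi Q\,ds>0$.
\qed

\begin{cor}\label{cor:full}
Let $d\ge2$ be an integer, and let $Q$ be single-peaked with index one. Then $L_\pm$ have the properties in Theorem \ref{thm:main}(ii).
\end{cor}

\pf We decompose $L_+$ in spherical harmonics. Degree zero is covered by Proposition \ref{prop:nondeg}. On functions $x_jh(r)$, the Laplacian acts on $h$ as the radial Laplacian of dimension $d+2$. The kernel element $h=-Q'/r$ is positive on $[0,r_0]$. By Lemma \ref{lem:osc}(i), $L_+\ge0$ in degree one, with kernel spanned by the $\pt_jQ$.

For $\ell\ge2$, \eqref{eq:sector} shows that the form in degree $\ell$ exceeds the form in degree one by at least
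\[
 (k_\ell-k_1)(k_\ell+k_1-2)\,\mathcal C(h)\ge\mathcal C(h).
\]
By density and Fatou's lemma, the form in degree $\ell$ is at least $\mathcal C(h)$ on its whole domain. It is therefore positive.

So $L_+$ has one negative eigenvalue on $L^2(\R^d)$. Since $\langle L_+Q,Q\rangle<0$, it is nonnegative on $(L_+Q)^\perp$. Hence $L_-=\frac1pL_++\frac{p-1}p(\Delta^2+1)$ is positive definite on that hyperplane. Together with $L_-Q=0$, this finishes the proof.
\qed

\section{Uniqueness}\label{sec:uniq}

We start at the endpoint of the deformation. There we use the convexity of the action of a monotone arc in the variable $|u'|^{3/2}$, a device from the theory of twist systems of van den Berg--Vandervorst \cite{VV}.

\begin{lem}\label{lem:base}
For $(d,p)=(1,2)$ there is at most one single-peaked solution.
\end{lem}

\pf Let $Q,\tilde Q$ be two such solutions, with $a=Q(0)$ and $\tilde a=\tilde Q(0)$. Since \eqref{eq:energy} vanishes and $Q''(0)<0$, we have $F(a)>0$. So $a,\tilde a\in(1,3/2)$. Put $u=(a/\tilde a)\tilde Q$. Then $S(u)\le S(\tilde Q)$, with equality only if $a=\tilde a$. We will show that $S(u)\ge S(Q)$, with equality only if $u=Q$ near the origin. Exchanging $Q$ and $\tilde Q$ then proves the lemma.

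We work on the half-line and split each action at the first zero. Let $-\sigma$ and $-\lambda\sigma$ be the slopes of $Q$ and $u$ at their first zeros, and put $E=\sigma Q''(z_0)>0$.

On the first arc, write $|Q'|^{3/2}=\varphi(Q)$, and likewise for $u$. The action of the arc is
\[
 J(\varphi)=\int_0^a\Big(\frac29\varphi'^2+F(\xi)\varphi^{-2/3}\Big)d\xi,
\]
which is strictly convex. The vanishing of \eqref{eq:energy} is its Euler--Lagrange equation $\varphi''=-\frac32F\varphi^{-5/3}$. Near $\xi=a$, both profiles are $O((a-\xi)^{3/4})$ and $\varphi'=O((a-\xi)^{-1/4})$. So the first variation has a boundary term only at $\xi=0$, where $\varphi'(0)=\frac32Q''(z_0)\sigma^{-1/2}$. Thus the action of the first arc of $u$, minus that of $Q$, is at least
\[
 -\tfrac23E(\lambda^{3/2}-1),
\]
with equality only if the arcs coincide.

Next translate both tails to start at $0$, and let $h$ be the tail of $u$ minus that of $Q$. By Lemma \ref{lem:size}, both take values in $[-3/10,3/10]$, where $F''\ge2/5$. Also $E\le\sqrt2\sigma^2$, by Lemma \ref{lem:decay}, $W_-\le1$, and the sharpness of \eqref{eq:flat}. By Taylor's formula and a rescaling of \eqref{eq:flat}, the difference of the tail actions is at least
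\[
 E(\lambda-1)+\frac12\int_0^\infty\Big(h''^2+\frac25h^2\Big)dx\ge E(\lambda-1)+\frac E3(\lambda-1)^2 .
\]
Here we used $\frac12(2/5)^{1/4}>\frac13$. The two lower bounds add up to $\frac13E\lambda(\sqrt\lambda-1)^2\ge0$.
\qed

\begin{prop}[Continuation]\label{prop:cont}
For real $d\ge1$ and $1<p<1+8/(d-4)_+$, there is at most one single-peaked solution of index one.
\end{prop}

\pf Join $(d,p)$ to $(1,2)$ by a path $(d_t,p_t)$, $0\le t\le1$, first lowering $d$ to $1$ and then moving $p$. Along it, $p-1$ and $\beta$ have positive lower bounds. Let $\mathcal X$ be the space of continuous functions on $[0,\infty)$ that vanish at infinity. Let $\Sigma\subset[0,1]\times\mathcal X$ consist of the pairs $(t,Q)$ for which $Q$ is single-peaked with index one for $(d_t,p_t)$. We show that $\Sigma\to[0,1]$ is a local homeomorphism and that $\Sigma$ is compact. The fibers then have constant cardinality, and Lemma \ref{lem:base} concludes the proof.

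\medskip
{\bf Step 1:} local continuation. Let $\mathcal Y=\{u\in C^2[0,\infty):u'(0)=0,\ u,u''\in\mathcal X\}$. As $|u'/r|\le\|u''\|_\infty$, the operator $\Delta:\mathcal Y\to\mathcal X$ is bounded and depends affinely on $d$. After complexification, $\Delta\pm i$ are isomorphisms, with the usual Green functions built from modified Bessel functions. Hence $G_d=(\Delta^2+1)^{-1}:\mathcal X\to\mathcal Y$ is norm continuous in $d$.

Equation \eqref{eq:Q} reads $Q=G_d(|Q|^{p-1}Q)$. Its linearization is $1-T$, where $T=pG_d|Q|^{p-1}$ is compact on $\mathcal X$ and norm continuous in $(d,p,Q)$. By Proposition \ref{prop:nondeg}, $1-T$ is invertible at each point of $\Sigma$. The implicit function theorem gives a unique local branch of solutions, continuous in $\mathcal Y$.

This branch is single-peaked, because $Q>1$ on $[0,r_1)$, $Q'(r_1)<0$, and $|Q|<1$ after $r_1$. The generalized eigenfunctions of $T$ with nonzero eigenvalue decay exponentially, and on them $T$ is symmetric for the form $A+M$. So these eigenvalues are real and semisimple, and the index is the number of them above $1$. Since $1$ is not an eigenvalue, the index is locally constant.

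\medskip
{\bf Step 2:} compactness. All constants below are uniform on $\Sigma$. Recall that $Q$ decreases up to $z_0$ and that $|Q|<1/3$ afterwards.

Choose $\theta\in(1/2,1)$ with $F''\le-c<0$ on $[\theta,\infty)$. The interval $\{Q\ge\theta\}$ has bounded length, since otherwise it would support two disjoint negative directions for $L_+$. Where $1/2\le Q\le\theta$, we have $\Delta^2Q\le-c'<0$. If this set contains $[R,2R]$, testing against a rescaled bump function gives $c'\le CR^{-4}$. Hence $|Q|\le1/2$ for $r\ge R_0$, with a uniform $R_0\ge1$.

For $r\ge R_0$, the equation $L_-Q=0$ has bounded coefficients and $W_-$ has a positive lower bound. By \eqref{eq:DtN} and local ODE estimates, $H(r)=\int_r^\infty(Q_2^2+W_-Q^2)\,ds$ satisfies
\[
 H(r)\le C\int_r^{r+1}Q^2ds\le C'\big(H(r)-H(r+1)\big).
\]
So $Q$ decays exponentially, uniformly on $\Sigma$. H\"older's inequality on $[0,R_0]$ now gives $M(Q)\le C+CN(Q)^{2/q}$. Hence $N(Q)\le C$ by \eqref{eq:Poh}.

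Let $a=Q(0)$ and $l=a^{-(p-1)/4}$. Since $|\Delta^2Q|\le a^p$,
\[
 \big|Q(r)-a-Q_2(0)r^2/(2d)\big|\le a\,(r/l)^4 .
\]
Taking $r=l$ and using $|Q|\le a$ gives $|Q_2(0)|l^2\le6da$. Thus $Q\ge a/2$ on $[0,l/4]$, and $N(Q)\ge ca^ql^d=ca^{2\beta}$. So $a\le C$.

It follows that the solutions are bounded in $\mathcal Y$ and precompact in $\mathcal X$. Any limit $Q$ is a radial solution such that $Q(0)\ge1$, $Q\ge-1/3$, and $\max\{Q,1/3\}$ is nonincreasing. It is single-peaked by Lemma \ref{lem:basic}(i). Its index is one, because eigenvalues of $T$ above $1$ persist under perturbation. Thus $\Sigma$ is compact.
\qed

\medskip\noindent
{\bf Proof of Theorem \ref{thm:main}.} By \eqref{eq:second} and Proposition \ref{prop:peak}, a real radial ground state has index one and is single-peaked up to sign. Proposition \ref{prop:cont} shows that it is unique up to sign, and Corollary \ref{cor:full} gives (ii).

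If $d\ge5$, every real ground state is a translate of a radial one by Lemma \ref{lem:sym}. If $p$ is odd, the same holds by \cite[Theorem 3]{LS}. That theorem states that ground states are radial and real, up to a translation and a phase, when $q$ is an even subcritical integer.

It remains to consider a complex minimizer $g+ih$ of $(A+M)/N^{2/q}$, in $H^2$ or in $H^2_{\rm rad}$. We use the standard inequality
\[
 N(g+ih)^{2/q}=\|g^2+h^2\|_{L^{q/2}}\le N(g)^{2/q}+N(h)^{2/q}.
\]
By minimality, equality holds, and each of $g,h$ is zero or a real minimizer. So they are multiples of translates of $Q$. Equality also makes $g^2$ and $h^2$ proportional, so the translations agree. This proves (i) and (iii).
\qed

\medskip\noindent
{\bf Proof of Corollary \ref{cor:stab}.} By \eqref{eq:range}, $\phi=\frac1{p-1}Q+\frac14x\cdot\nabla Q$ satisfies $L_+\phi=-Q$. Hence
\[
 \langle L_+\phi,\phi\rangle=-\Big(\frac1{p-1}-\frac d8\Big)M(Q)<0 .
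\]
With Theorem \ref{thm:main}(ii), this shows that $L_+$ is coercive in $H^2$ on $\{Q,\pt_1Q,\dots,\pt_dQ\}^\perp$, and that $L_-$ is coercive on $Q^\perp$. These are the hypotheses of the Lyapunov argument of Weinstein \cite{W} and Grillakis--Shatah--Strauss \cite{GSS}, which derives orbital stability from the conservation of $S$ and $M$.
\qed

\end{document}
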